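# Non-Elementary Bounds for Rank-2 Modal Logic: The McKinsey Axiom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many modal logics with axioms of rank 1 are placed in PSPACE by one generic algorithm, which searches for a shallow model. Shallow models are available at higher rank too, but no comparable bound has been found there. We show that even an elementary bound fails for the best-known axiom of rank 2: the McKinsey logic $KM=K+\Box\Diamond p\to\Diamond\Box p$ is TOWER-complete. The decision procedure that follows from Fine's work of 1975 is thus essentially optimal. We show moreover that global consequence in $KM$ is undecidable and incomplete for Kripke frames, and that adding $\Box\Box p\to\Box\Box\Box p$ yields a Kripke incomplete logic axiomatised by two modal reduction principles. All these results come from a self-dual calculus in which the unsatisfiable sets of clauses at one stage become the clauses of the next.

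## 1. Introduction

A general theory of the complexity of modal logics should derive the cost of reasoning from the shape of the axioms. For axioms of rank 1, where each variable lies under exactly one modal operator, Schröder and Pattinson [2009] provide such a theory. They construct shallow models, prove a weak subformula property, and obtain a PSPACE bound whenever the rules are suitably tractable. The approach extends to non-iterative axioms [Schröder and Pattinson 2008], and they leave its extension to higher rank open.

There is a natural place to start. Fine [1975] proved the finite model property for all extensions of $KD$ by axioms of finite rank, and his models are shallow as well. The standard example is the rank-2 axiom of McKinsey,
$$\Box\Diamond p\to\Diamond\Box p. \tag{M}$$
Its logic $KM$ has long served as a test case in modal logic. It is not canonical [Goldblatt 1991] and not compact [Wang 1992], but by Fine's theorem it is decidable. However, the width of Fine's models is a tower of exponentials, while the best previous lower bound we know of is PSPACE-hardness by the method of Ladner [1977].

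We close this gap and prove the following.

1. $KM$ is TOWER-complete. For each $k\ge1$, its theorems of modal depth at most $18k+19$ already form a $k$-NEXPTIME-hard set.
2. Global consequence in $KM$ is undecidable, and it is incomplete with respect to Kripke frames.
3. The logic $KM+\Box\Box p\to\Box\Box\Box p$ is Kripke incomplete and undecidable.

The third result concerns *modal reduction principles*, i.e. axioms $\alpha p\to\beta p$ where $\alpha$ and $\beta$ are strings of boxes and diamonds. Over $K4$, these always yield logics with the finite model property [Zakharyaschev 1997]. Their behaviour over $K$ is posed as a problem by Zakharyaschev et al. [2001] and by Wolter and Zakharyaschev [2007]; see Ostropolski-Nalewaja and Lyon [2024] for a recent positive result. Our example shows that even Kripke completeness can fail.

Each of these phenomena has been observed in other logics. The bimodal product $K\times K$ is non-elementary [Göller et al. 2015]. Logics that lose decidability or completeness on passing to global consequence were constructed by Spaan [1993] and Kracht [1999], respectively. The axiom (M) occurs, together with axioms of other shapes, in incomplete logics of Thomason [1972] and van Benthem [1978]. Here the first two results need only one modal operator and one textbook axiom.

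The method rests on a combinatorial reading of (M): the successor sets of the successors of any state form a hypergraph that is not 2-colourable. (Colourings are also used by Goldblatt and Hodkinson [2007] to study this axiom.) We turn this into the statement that every state is an unsatisfiable set of clauses. Such a state serves as a clause for its predecessors, and as a variable for theirs. We show that this process can be programmed, and that it is self-dual. We can therefore build one large object from the leaves of a model and another from its root, and let their product carry a tiling.

Section 2 recalls the McKinsey logic and the upper bound. Sections 3 and 4 develop the calculus of clause systems, and Section 5 connects it with modal logic. The lower bound is proved in Section 6, and undecidability and incompleteness in Section 7.

## 2. The McKinsey Logic

We use the basic modal language and standard facts about it [Blackburn et al. 2001]. A *logic* is a normal unimodal logic. A formula has *rank* $n$ if every occurrence of a variable lies under exactly $n$ modal operators. We write $\Box^{<n}\phi$ for $\bigwedge_{i<n}\Box^i\phi$, and put
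$$KM=K+(\mathrm M),\qquad KM4_2=KM+\Box\Box p\to\Box\Box\Box p .$$
Over $K$, (M) is equivalent to $\Diamond(\Box p\vee\Box\neg p)$. In particular, $KM$ contains $\Diamond\top$.

**Definition 2.1.** A *model of* a logic $L$ is a Kripke model in which all theorems of $L$ hold at all states. An *$L$-frame* is a frame that validates $L$. A formula $\phi$ is a *global consequence* of $\theta$, written $\theta\vdash_L\phi$, if it is derivable from $L\cup\{\theta\}$ by modus ponens and necessitation.

A model of $L$ need not be based on an $L$-frame. It suffices that all substitution instances of the axioms hold everywhere. A formula is $L$-consistent iff it holds at some state of a model of $L$. Moreover, $\theta\vdash_L\phi$ iff $\Box^{<n}\theta\to\phi\in L$ for some $n$.

A *colouring* assigns to each state a sign $+$ or $-$. It is *definable* if the states of colour $+$ form the extension of a formula. A state is *monochrome* if all its successors have the same colour. The second form of (M) gives the following.

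**Lemma 2.2.** *A Kripke model is a model of $KM$ iff under each definable colouring, every state has a monochrome successor. A frame is a $KM$-frame iff this holds under all colourings.* ∎

Put $\exp_0(m)=m$ and $\exp_{n+1}(m)=2^{\exp_n(m)}$. The class TOWER consists of the problems decidable in time $\exp_{f(n)}(1)$ for some elementary function $f$. Hardness refers to elementary many-one reductions, and no TOWER-hard problem is elementary [Schmitz 2016]. We recall the proof of the upper bound.

**Proposition 2.3** [Fine 1975]. *A $KM$-consistent formula of depth $n$ in $r$ variables is satisfiable in a $KM$-frame with at most $1+\sum_{k\le n}a_k$ states, where $a_0=2^r$ and $a_{k+1}=2^{r+a_k}$. Hence $KM$ is in TOWER.*

*Proof.* Let $\Phi_k$ be the set of formulas of depth at most $k$ in the given variables, and let $W_k$ be the set of its maximal $KM$-consistent subsets. Then $|W_k|\le a_k$, and each $v\in W_k$ is axiomatised by a single formula $\chi_v\in\Phi_k$.

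Take the disjoint union of $W_0,\dots,W_n$ and a reflexive sink. Let $u\in W_{k+1}$ see $v\in W_k$ iff $\Diamond\chi_v\in u$, and let the states of $W_0$ see the sink. Under the evident valuation, the usual induction shows that a state in $W_k$ satisfies exactly those formulas of $\Phi_k$ that it contains.

Every subset of $W_k$ is defined by a formula in $\Phi_k$, and the corresponding instance of (M) belongs to each $u\in W_{k+2}$. So (M) is valid at $u$. It is valid at the remaining states because the frame is serial and two steps from these states lead only to the sink. A search through all frames of the given size now decides $KM$. ∎

Fine's argument applies to every extension of $KD$ by finitely many axioms of finite rank. Our lower bound will show that $KM$ is as hard as any such logic.

## 3. Clause Systems

We now introduce the calculus. Apart from label sets, the sets involved may be infinite. This will matter only in Section 7.

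**Definition 3.1.** A *label set* is a finite set $Q$ with a map $\operatorname{sgn}:Q\to\{+,-\}$. A *$Q$-system* $\mathcal S$ consists of a set of *variables* and, for each $t\in Q$, a *family* of sets of variables, called *$t$-edges*. A *$t$-clause* is a pair $(t,e)$ where $e$ is a $t$-edge. We write $\mathrm{Cl}(\mathcal S)$ for the set of all clauses, and $\mathrm{Cl}_P(\mathcal S)$ for the set of those with labels in $P\subseteq Q$.

A *valuation* $\kappa$ assigns a sign to each variable. It *satisfies* $(t,e)$ if $\kappa(v)=\operatorname{sgn}t$ for some $v\in e$. The system $\mathbf 1$ has no variables, and its only edge for each label is $\emptyset$.

Thus each clause is purely positive or purely negative, and the clauses of $\mathbf 1$ are never satisfied.

**Definition 3.2.** A *layer* $\lambda:Q\to Q'$ assigns to each $t\in Q'$ three subsets $A(t),B(t),U(t)$ of $Q$, its *active*, *background* and *unit* labels. For a $Q$-system $\mathcal S$, the $Q'$-system $\lambda\mathcal S$ has $\mathrm{Cl}(\mathcal S)$ as its set of variables. Its $t$-edges are

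- the sets $e\subseteq\mathrm{Cl}_{A(t)}(\mathcal S)$ such that $e\cup\mathrm{Cl}_{B(t)}(\mathcal S)$ is unsatisfiable, and
- the singletons $\{x\}$ with $x\in\mathrm{Cl}_{U(t)}(\mathcal S)$.

A *program* is a composable sequence $\pi=\lambda_n\cdots\lambda_1$ of layers, applied from right to left. Its length is denoted $|\pi|$.

When we describe a layer, any of $A(t),B(t),U(t)$ that we do not mention is empty.

**Definition 3.3.** Let $\mathcal S$ and $\mathcal T$ be $Q$-systems with sets of variables $V$ and $V'$. A *morphism* $\mathcal S\to\mathcal T$ is a partial map $h$ from $V$ to $V'$ such that, for all $t$, the image of each $t$-edge includes a $t$-edge. We write $\mathcal S\simeq\mathcal T$ if there are morphisms in both directions.

The two systems are *compatible* if there is a map $\mu:V\times V'\to\{+,-\}$ that takes the value $\operatorname{sgn}t$ somewhere on $e\times e'$ whenever $e$ is a $t$-edge of $\mathcal S$ and $e'$ is a $t$-edge of $\mathcal T$.

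Up to $\simeq$, we may delete variables that occur in no edge and add supersets of edges. Morphisms preserve the existence of $t$-clauses. Every system has a morphism to $\mathbf 1$, and a system is compatible with $\mathbf 1$ iff it has no clauses.

**Lemma 3.4.** *Let $h:\mathcal S\to\mathcal S'$ be a morphism.*

1. *For every layer $\lambda$, there is a morphism $\lambda\mathcal S\to\lambda\mathcal S'$.*
2. *Every system compatible with $\mathcal S'$ is compatible with $\mathcal S$.*

*Proof.* (1) For each clause $x=(t,e)$ of $\mathcal S$, choose a clause $h'(x)=(t,e')$ of $\mathcal S'$ with $e'\subseteq h[e]$. If $\kappa$ satisfies $h'(x)$, then every total extension of $\kappa\circ h$ satisfies $x$. So $h'$ preserves labels and takes unsatisfiable sets to unsatisfiable sets. Hence it is a morphism.

(2) Compose the witnessing map with $h$ and extend it arbitrarily. ∎

The *transpose* of $\lambda:Q\to Q'$ is the layer $\lambda^\top:Q'\to Q$ given by
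$$A^\top(s)=\{t\mid s\in A(t)\},\quad B^\top(s)=\{t\mid s\in U(t)\},\quad U^\top(s)=\{t\mid s\in B(t)\}.$$
Note that background and unit labels change places. A program is transposed by transposing its layers and reversing their order.

**Theorem 3.5 (Transposition).** *The systems $\lambda\mathcal S$ and $\mathcal T$ are compatible iff $\mathcal S$ and $\lambda^\top\mathcal T$ are compatible.*

*Proof.* Consider the following condition. There are valuations $\alpha_x$ of $\mathcal T$ for $x\in\mathrm{Cl}(\mathcal S)$, and valuations $\beta_y$ of $\mathcal S$ for $y\in\mathrm{Cl}(\mathcal T)$, such that for every $s$-clause $x$ of $\mathcal S$ and every $t$-clause $y$ of $\mathcal T$,
$$\begin{aligned}
s\in A(t)&\implies \alpha_x\models y\ \text{ or }\ \beta_y\models x,\\
s\in B(t)&\implies \beta_y\models x,\\
s\in U(t)&\implies \alpha_x\models y.
\end{aligned}$$
The condition is unchanged if we exchange $\mathcal S$ and $\mathcal T$ and transpose $\lambda$. So it suffices to show that it expresses compatibility of $\lambda\mathcal S$ and $\mathcal T$.

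A map $\mu$ for these two systems is the same as a family of valuations $\alpha_x=\mu(x,\cdot)$. Put $F_y=\{x\mid\alpha_x\not\models y\}$. Then $\mu$ witnesses compatibility iff for every $t$ and every $t$-clause $y$, the set $F_y$ includes no $t$-edge of $\lambda\mathcal S$. By Definition 3.2, this means that $F_y$ is disjoint from $\mathrm{Cl}_{U(t)}(\mathcal S)$ and that some valuation $\beta_y$ satisfies
$$(F_y\cap\mathrm{Cl}_{A(t)}(\mathcal S))\cup\mathrm{Cl}_{B(t)}(\mathcal S).$$
These are the three implications above. ∎

**Corollary 3.6.** *Let $\pi$ and $\rho$ be programs with the same target. Then $\pi\mathbf 1$ and $\rho\mathbf 1$ are compatible iff $\rho^\top\pi\mathbf 1$ has no clauses. In particular, $\rho\mathbf 1$ has a clause iff $\rho^\top\mathbf 1$ has one.*

*Proof.* By repeated transposition, $\pi\mathbf 1$ is compatible with $\rho\mathbf 1$ iff $\rho^\top\pi\mathbf 1$ is compatible with $\mathbf 1$. For the second claim, let $\pi$ be empty. ∎

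**Remark 3.7.** Theorem 3.5 is similar in spirit to adjunctions between digraph functors [Foniok and Tardif 2015] and to round elimination in distributed computing [Brandt 2019]. There, too, a construction on instances is traded for one on constraints.

**Definition 3.8.** Let $\lambda:Q\to Q$ be a layer. A label $t$ *survives* if $\lambda^n\mathbf 1$ has a $t$-clause for all $n$.

Lemma 3.4 gives morphisms $\lambda^{n+1}\mathbf 1\to\lambda^n\mathbf 1$, so it suffices to check infinitely many $n$.

A single layer can describe a program with a loop. Let $\rho:P\to P$ be a nonempty program, and let $\pi:P\to P'$ be a possibly empty program. Rename the label sets apart, identifying only the two ends of $\rho$ and the source of $\pi$. The union of all the layers is then a layer $\lambda$ on the union of the label sets, which we call the *lasso* of $\pi$ and $\rho$. For $t\in P'$, the $t$-edges of $\lambda^{|\pi|+n|\rho|}\mathcal S$ are those of $\pi\rho^n\mathcal S_P$, where $\mathcal S_P$ is the restriction of $\mathcal S$ to the labels in $P$.

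## 4. Programming with Layers

We next show that a bounded number of layers suffices for two operations: making an existential definition, and turning a set of edges into a new domain.

**Definition 4.1.** A *template* of type $(D_1,\dots,D_k)$ is a set $H$ of subsets, again called edges, of the disjoint union $D_1+\dots+D_k$. Its *predicate* is defined for $X_i\subseteq D_i$ by
$$H(X_1,\dots,X_k)\iff X_1+\dots+X_k\text{ includes no edge of }H.$$
The template $\Delta_k$ of type $(D,\dots,D)$ has one edge for each $d\in D$, consisting of the $k$ copies of $d$. Its predicate is $X_1\cap\dots\cap X_k=\emptyset$.

If two templates have the same predicate, then each edge of either includes an edge of the other. They are therefore interchangeable up to $\simeq$.

**Definition 4.2.** A *library* $\mathcal L$ is a finite list of sets, its *sorts*, together with a finite list of templates over them in whose types no sort occurs more than three times.

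A system is *over* these sorts if its variables are partitioned into finitely many *registers*, each a copy of a sort, and each family is some template placed on a tuple of distinct registers. Its *layout* records the sorts, registers, signed labels and placements by name only.

The *standard system* $\langle\mathcal L\rangle$ has three registers per sort. It has the following families, each once with either sign:

- $\Delta_1$ on each register;
- $\Delta_3$ on the three registers of each sort;
- each template of $\mathcal L$, on the first registers of the appropriate sorts.

A valuation assigns to each register a subset of its sort, namely the set of variables with value $+$. A template $H$ under a negative label then asserts $H(X_1,\dots,X_k)$. Under a positive label it asserts $H(\overline X_1,\dots,\overline X_k)$, where the bar denotes complement.

We write $\mathcal S\leadsto_n\mathcal S'$ if $\pi\mathcal S\simeq\mathcal S'$ for a program $\pi$ of length $n$. By Lemma 3.4, such steps compose. In Lemmas 4.3 and 4.5, **the program depends only on the layouts and on the defining formulas**, and is computable from these in polynomial time. It does not depend on the actual sets and templates.

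Our programs use two moves. Suppose that each register $r$ of $\mathcal S$ carries $\Delta_1$ under a positive label $u_r$. The $u_r$-clauses are the positive unit clauses over $r$. As variables of $\lambda\mathcal S$, they form a new copy of $r$.

*Projection.* Let $A(t)=\{u_{r_1},\dots,u_{r_k}\}$ and $B(t)=B$. Then the family of $t$ is a template on the copies of $r_1,\dots,r_k$. Its predicate holds of $X_1,\dots,X_k$ iff some valuation satisfying $\mathrm{Cl}_B(\mathcal S)$ assigns a superset of $X_i$ to $r_i$ for each $i$.

In particular, if $B$ consists of one negative label carrying $H$ on $r_1,\dots,r_k$, then this is the predicate of $H$. So we can *carry over* $H$ to the next system, with either sign and under any number of labels.

*Tagging.* Let $s$ be a negative label carrying $H$ on $r_1,\dots,r_k$. The $s$-clauses form a new register, whose sort is the set $H$. Putting $U(t)=\{s\}$ yields $\Delta_1$ on this register. Putting $A(t)=\{u_{r_1},\dots,u_{r_k},s\}$ yields, up to supersets of edges, the template
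$$H^\bullet=\{e+\{e\}\mid e\in H\}\quad\text{of type }(D_1,\dots,D_k,H).$$
Indeed, a set of positive unit clauses and negative clauses is unsatisfiable iff it contains some negative clause together with the unit clauses for all its variables. Explicitly,
$$H^\bullet(X_1,\dots,X_k,Z)\iff\text{no }e\in Z\text{ is included in }X_1+\dots+X_k .$$

Tagging $\Delta_1$ gives $\Delta_2$, and tagging $\Delta_2$ gives $\Delta_3$. Hence two layers suffice to *triple* a register, i.e. to extend it to three registers carrying $\Delta_1$ and $\Delta_3$, while the other families are carried over. Tagging $H$ and then tripling the new register proves the next lemma.

**Lemma 4.3 (New sorts).** *Let $H$ be a template of $\mathcal L$, and let $\mathcal L'$ extend $\mathcal L$ by the new sort $H$ and the template $H^\bullet$. Then $\langle\mathcal L\rangle\leadsto_3\langle\mathcal L'\rangle$.* ∎

The following notion adapts the primitive positive definitions used in constraint satisfaction [Schaefer 1978].

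**Definition 4.4.** A template over the sorts of $\mathcal L$ is *definable* in $\mathcal L$ if its predicate is expressed by a formula $\exists Y_1\dots\exists Y_m.\,\psi$ of the following kind. The $Y_i$ range over subsets of sorts, and $\psi$ is a conjunction of predicates of $\Delta_1$ or of templates of $\mathcal L$, applied to Boolean terms in the set variables.

For example, every $\Delta_k$ is definable.

**Lemma 4.5 (Definitions).** *Let $\mathcal S$ be a system over the sorts of $\mathcal L$ all of whose families are definable in $\mathcal L$. Then $\langle\mathcal L\rangle\leadsto_3\mathcal S$.*

*Proof.* The first layer carries over all families and repeats each label $u_r$ as often as will be needed. The second layer thereby has any desired number of copies of each register at its disposal. It can carry over each family, with either sign, to any choice of copies of its registers. We create only the placements used below.

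We determine which conditions on copies can be imposed by a set of labels of the resulting system, using fresh copies as auxiliary registers.

- The two signs of $\Delta_1$ make a copy empty or full.
- Let $X,Y$ be copies of different registers of one sort, and let $Z,Z'$ be fresh copies of the third register. Make $Z$ full and $Z'$ empty. Impose $\Delta_3$ negatively on $X,Y,Z$ and positively on $X,Y,Z'$. This says exactly that $Y=\overline X$.
- Any two vertices of a triangle, equal or not, are joined by walks of lengths 2 and 3. Chaining the previous construction, we can thus impose either $Y=X$ or $Y=\overline X$ on any two copies of the same sort.
- Consequently, every available predicate can be imposed on arbitrary copies or their complements, with repetitions allowed. We impose it on fresh copies and link these to the given ones.
- The equation $Z=X\cap Y$ is the conjunction of $\Delta_3(X,Y,\overline Z)$, $\Delta_3(Z,Z,\overline X)$ and $\Delta_3(Z,Z,\overline Y)$. So all Boolean terms are available.

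Now choose distinct copies to represent the registers of $\mathcal S$. For each family of $\mathcal S$, we obtain a set $B$ of labels whose satisfying valuations, restricted to the registers of that family, are exactly the tuples satisfying its defining formula. This set of tuples is closed under taking subsets, because it is the predicate of a template. Projection with background $B$ therefore produces the family in the third layer. ∎

**Corollary 4.6.** *Let $\mathbf 1$ have a single label. Then $\mathbf 1\leadsto_6\mathcal S$ for every finite system $\mathcal S$, by a program computable from $\mathcal S$ in polynomial time.*

*Proof.* One layer with unit labels produces a one-element register carrying $\Delta_1$ with both signs. Two more layers triple it. Regard each variable $v$ of $\mathcal S$ as a register $X_v$ of this one-element sort. The family of $t$ is defined by $\bigwedge_e\Delta_1(\bigcap_{v\in e}X_v)$, where $e$ ranges over the $t$-edges. Apply Lemma 4.5. ∎

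## 5. The Model Construction

We now express the iteration of a layer $\lambda:Q\to Q$ in $KM$. The axiom speaks about edges that receive both colours, whereas a clause asks for one particular colour. To bridge the difference, we add to each clause some states whose colour is held constant.

Take propositional variables $c$, $p$ and $r_t$ for $t\in Q$, and put
$$c_+=c\wedge p,\qquad c_-=c\wedge\neg p,\qquad q_t=r_t\wedge\bigwedge_{s\ne t}\neg r_s .$$
A state satisfying $c_\sigma$ is a *constant of sign* $\sigma$. A state satisfying $q_t$ has *label* $t$. Writing $-\sigma$ for the sign opposite to $\sigma$, define
$$\gamma_t=(\Diamond c_+\wedge\Diamond c_-)\ \vee\bigvee_{s\in A(t)}(\neg c\wedge q_s\wedge\Diamond c_{-\operatorname{sgn}s})\ \vee\bigvee_{s\in B(t)}(q_s\wedge\Diamond c_{-\operatorname{sgn}s}),$$
$$\theta_\lambda=\bigwedge_{t\in Q}\Big(q_t\to\Box\gamma_t\vee\bigvee_{s\in U(t)}\Diamond(\neg c\wedge q_s)\Big).$$
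The formula $\theta_\lambda$ has depth 2 and size polynomial in $|Q|$.

**Theorem 5.1 (Simulation).** *Let $t\in Q$.*

1. *The formula $q_t\wedge\Box^{<n}\theta_\lambda$ is $KM$-consistent iff $\lambda^n\mathbf 1$ has a $t$-clause.*
2. *If $t$ survives, then there is a model of $KM4_2$ in which $\theta_\lambda$ holds everywhere and $q_t$ holds somewhere.*
3. *If $\theta_\lambda$ holds everywhere and $q_t$ somewhere in a model based on a $KM$-frame, then there is a system $\mathcal W$ with a $t$-clause and a morphism $\mathcal W\to\lambda\mathcal W$.*

The proof takes up the rest of the section. We first pass from models to systems.

Fix a model of $KM$, and let $N(w)$ be the set of non-constant successors of $w$. For a set $W$ of states, define the $Q$-system $\mathcal S(W)$ as follows. Its variables are all non-constant states of the model. Its $t$-edges are the sets $N(w)$ for states $w\in W$ with label $t$. A partial map on states is *definable* if each of its fibres is the extension of a formula.

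**Lemma 5.2.** *Let $\theta_\lambda$ hold on $W'$, let $W$ contain all successors of states in $W'$, and let $h:\mathcal S(W)\to\mathcal S$ be a morphism. Assume that either*

- *(a) the model is based on a $KM$-frame, or*
- *(b) $\mathcal S$ is finite and $h$ is definable.*

*Then there is a morphism $h':\mathcal S(W')\to\lambda\mathcal S$, which is definable in case (b).*

*Proof.* Whenever $v$ has label $s$ and $h[N(v)]$ includes an $s$-edge of $\mathcal S$, choose such an edge $e$ and put $g(v)=(s,e)$. Since $h$ is a morphism, $g$ is defined on all labelled states of $W$. Let $h'$ be the restriction of $g$ to non-constant states.

In case (b), choose the first suitable edge in a fixed order. If $\delta_a$ defines $h^{-1}(a)$, then $e\subseteq h[N(v)]$ is expressed by $\bigwedge_{a\in e}\Diamond\delta_a$. So $h'$ is definable.

Let $w\in W'$ have label $t$. If some $v\in N(w)$ has a label in $U(t)$, then $\{h'(v)\}$ is a $t$-edge, as required. Otherwise $w\models\Box\gamma_t$. We claim that in this case
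$$e=\{h'(v)\mid v\in N(w)\text{ has a label in }A(t)\}$$
is a $t$-edge. If not, some valuation $\kappa$ satisfies $e\cup\mathrm{Cl}_{B(t)}(\mathcal S)$. Colour constants by their signs, states in the domain of $h$ by $\kappa\circ h$, and all other states by $-$. In case (b) this colouring is definable.

Each successor $v$ of $w$ satisfies $\gamma_t$. If $v\models\Diamond c_+\wedge\Diamond c_-$, then $v$ is not monochrome. Otherwise, $v$ has a label $s$, it has a constant successor of sign $-\operatorname{sgn}s$, and $g(v)\in e\cup\mathrm{Cl}_{B(t)}(\mathcal S)$. Since $\kappa$ satisfies $g(v)$, the state $v$ also has a successor of colour $\operatorname{sgn}s$. Thus $w$ has no monochrome successor, contradicting Lemma 2.2. ∎

In the converse construction, states called *pins* force the constants to take their intended colours. The states $k_+,k_-$ are included for the sake of Theorem 5.1(2).

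**Lemma 5.3.** *If $\lambda^n\mathbf 1$ has a $t$-clause, then $q_t\wedge\Box^{<n}\theta_\lambda$ is satisfied in a finite model with unlabelled states $d_+,d_-,k_+,k_-$ such that*

- *(i) $d_\sigma$ sees only itself, and $k_\sigma$ sees exactly $d_+$ and $d_-$;*
- *(ii) every state either sees one of $k_+,k_-$ or sees only states among $d_+,d_-$;*
- *(iii) under every colouring, every state has a monochrome successor other than $k_+,k_-$.*

*In particular, the model is based on a $KM$-frame.*

*Proof.* Let $d_\sigma$ and $k_\sigma$ be constants of sign $\sigma$ with successors as in (i), and let $C_{-1}$ be the set of these four states. For $i=0,\dots,n$, add the following new states of *level* $i$.

- For each clause $x$ of $\lambda^i\mathbf 1$, add states $x^0,x^+,x^-$ with the label of $x$. The first is non-constant, and the others are constants of the indicated signs.
- For each $z\in C_{i-1}$, add two unlabelled constants, one of each sign. These are the *pins for $z$*.

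Let $C_i$ consist of $C_{-1}$ and the constants of level $i$.

If $z$ has sign $\sigma$, then each pin for $z$ sees $z$ and $d_{-\sigma}$. If $z\notin C_{-1}$, it also sees $k_{-\sigma}$.

Let $x=(s,e)$ be a clause of $\lambda^i\mathbf 1$, and let $\sigma=\operatorname{sgn}s$. The three states for $x$ have the same successors. These are $k_{-\sigma}$, the states $y^0$ of level $i-1$ for $y\in e$, and in addition the following.

- (A) If $i=0$, or if $e=\{y\}$ where $y$ has a label in $U(s)$, they see $d_{-\sigma}$.
- (B) Otherwise, they see the states $y^{-\sigma}$ for $y\in\mathrm{Cl}_{B(s)}(\lambda^{i-1}\mathbf 1)$, and all pins of level $i-1$ that have sign $-\sigma$.

In either case, all their constant successors belong to $C_{i-1}$ and have sign $-\sigma$.

Properties (i) and (ii) hold by construction. The formula $\theta_\lambda$ holds at unlabelled states. It also holds at labelled states of positive level: in case (A) by the diamond disjunct, and in case (B) by $\Box\gamma_s$, since pins and $k_\pm$ satisfy $\Diamond c_+\wedge\Diamond c_-$. Hence $q_t\wedge\Box^{<n}\theta_\lambda$ holds at every state of level $n$ with label $t$.

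It remains to prove (iii). As $d_+$ and $d_-$ are always monochrome, only states of type (B) need attention. Let such a state belong to the clause $(s,e)$ of level $i$. Suppose that under a colouring $\chi$, none of its successors other than $k_\pm$ is monochrome.

The pin for $d_+$ shows that $\chi(d_+)\ne\chi(d_-)$. After exchanging the colours if necessary, we have $\chi(d_\tau)=\tau$ for both signs $\tau$. The pins for $k_\pm$ then give $\chi(k_\tau)=\tau$. The remaining pins show that every constant in $C_{i-2}$ is coloured by its sign.

Now let $y=(s',e')$ belong to $e\cup\mathrm{Cl}_{B(s)}(\lambda^{i-1}\mathbf 1)$. One of the states for $y$ is a successor of our state, so it is not monochrome. Its constant successors all have colour $-\operatorname{sgn}s'$. Hence $\chi(z^0)=\operatorname{sgn}s'$ for some $z\in e'$. Thus the valuation $z\mapsto\chi(z^0)$ satisfies $e\cup\mathrm{Cl}_{B(s)}(\lambda^{i-1}\mathbf 1)$. But in case (B), this set is unsatisfiable by Definition 3.2. ∎

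*Proof of Theorem 5.1.* (1) 'If' is Lemma 5.3. For 'only if', let the formula hold at a state $w$ in a model of $KM$. Let $W_i$ consist of the states reachable from $w$ in at most $n-i$ steps. The empty map is a definable morphism $\mathcal S(W_0)\to\mathbf 1$. Applying Lemma 5.2(b) $n$ times gives a morphism $\mathcal S(W_n)\to\lambda^n\mathbf 1$, and $\mathcal S(W_n)$ has the $t$-edge $N(w)$.

(2) Take a non-principal ultraproduct of the models of Lemma 5.3 for $n\in\mathbb N$. Let $w$ be the state given by the satisfying states of the factors, and let $d_\pm,k_\pm$ be given by their namesakes. Call a subset *internal* if it is an ultraproduct of subsets of the factors. By Łoś's theorem, $w$ satisfies $q_t$ and every $\Box^j\theta_\lambda$. Moreover (i) and (ii) hold, and (iii) holds for internal colourings.

Let $W$ be the submodel generated by $w,k_+,k_-$. Then $\theta_\lambda$ holds throughout $W$. Modify $W$ by letting $k_+$ and $k_-$ see all its states. This preserves $\theta_\lambda$: the successors of labelled states are unchanged, and the formulas $\Diamond c_\sigma$ occur only positively in each $\gamma_s$.

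In the modified model, the extension of every formula has the form $X\cap W$ with $X$ internal. This follows by induction on formulas. In the modal step, the modification affects only two states, and internal sets are closed under finite changes. By (iii), every state therefore has, under each definable colouring, a monochrome successor whose successors were not modified. So we have a model of $KM$.

Finally, a state that sees $k_+$ or $k_-$ reaches all of $W$ in two steps. Every other state sees only states among $d_\pm$, so it reaches the same states in two steps as in three. Hence $\Box\Box p\to\Box\Box\Box p$ is valid.

(3) Let $W$ be the set of all states and put $\mathcal W=\mathcal S(W)$. Apply Lemma 5.2(a) to the identity morphism, with $W'=W$. ∎

## 6. The TOWER Lower Bound

We first show that one fixed program performs exponentiation. For a nonempty set $D$, let $\mathcal L(D)$ be the library with the single sort $D$ and two templates:

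- $E=\{D\}$ of type $(D)$, so that $E(X)$ holds iff $X\ne D$;
- $J=\{\{d\}+\{d'\}\mid d,d'\in D\}$ of type $(D,D)$, so that $J(X,Y)$ holds iff $X=\emptyset$ or $Y=\emptyset$.

**Lemma 6.1.** *$\langle\mathcal L(D)\rangle\leadsto_9\langle\mathcal L(\mathcal P D)\rangle$, by a program that does not depend on $D$.*

*Proof.* The template $H=\{G+\overline G\mid G\subseteq D\}$ is defined by $H(X,Y)\iff E(X\cup Y)$. Add it to the library by Lemma 4.5, and make it a sort by Lemma 4.3. Identify this sort with $\mathcal PD$. For $Z\subseteq\mathcal PD$ we then have
$$H^\bullet(X,\overline X,Z)\iff X\notin Z,\qquad H^\bullet(D,D,Z)\iff Z=\emptyset .$$
Since $D\ne\emptyset$, the predicate $H^\bullet(\emptyset,\emptyset,Z)$ always holds. Also, $J(X,\overline X)$ holds iff $X\in\{\emptyset,D\}$. The two templates $E',J'$ of $\mathcal L(\mathcal PD)$ are therefore defined by
$$\begin{aligned}
E'(Z)&\iff\exists X.\ H^\bullet(X,\overline X,Z),\\
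J'(Z,Z')&\iff\exists X.\ J(X,\overline X)\wedge H^\bullet(X,X,Z)\wedge H^\bullet(\overline X,\overline X,Z').
\end{aligned}$$
A second application of Lemma 4.5 completes the proof. ∎

Compatibility of two systems over $D$ asserts the existence of binary relations on $D$. This is enough to describe a grid.

**Definition 6.2.** A *domino system* consists of a finite set $\Sigma$ of tiles, relations $\mathit{Hor},\mathit{Ver}\subseteq\Sigma^2$ and a tile $o$. A *tiling* is a map $\tau:\mathbb N^2\to\Sigma$ such that $\tau(0,0)=o$ and, for all $i,j$,
$$(\tau(i,j),\tau(i+1,j))\in\mathit{Hor},\qquad(\tau(i,j),\tau(i,j+1))\in\mathit{Ver}.$$
It is *$N$-bounded* if it has at most $N$ distinct columns $\tau(i,\cdot)$ and at most $N$ distinct rows $\tau(\cdot,j)$.

**Lemma 6.3.** *From a domino system, one can compute in polynomial time the layouts of two systems $\mathcal S(D)$ and $\mathcal T(D)$, with families definable in $\mathcal L(D)$, such that for every finite nonempty $D$ these systems are compatible iff there is a $|D|$-bounded tiling.*

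*Proof.* Consider the following conditions on relations $T_a$ ($a\in\Sigma$) and $F,G,F',G'$ on $D$.

1. The $T_a$ cover $D\times D$, and $T_o\neq\emptyset$.
2. $\forall x\exists y\,F(x,y)$, $\ \forall y\exists x\,G(x,y)$, $\ \forall y\exists x\,F'(x,y)$ and $\forall x\exists y\,G'(x,y)$.
3. If $(a,b)\notin\mathit{Hor}$, then $T_a(x,y)\wedge F(x,y')\wedge T_b(x',y)\wedge G(x',y')$ never holds.
4. If $(a,b)\notin\mathit{Ver}$, then $T_a(x,y)\wedge T_b(x,y')\wedge F'(x',y)\wedge G'(x',y')$ never holds.

*Such relations yield a bounded tiling.* By (1), choose $\tau_0:D^2\to\Sigma$ such that $(x,y)\in T_{\tau_0(x,y)}$ for all $x,y$, and such that $\tau_0(x_0,y_0)=o$ for some $x_0,y_0$. By (2), there are maps $f,g:D\to D$ with
$$\forall x\exists y'.\ F(x,y')\wedge G(f(x),y'),\qquad\forall y\exists x'.\ F'(x',y)\wedge G'(x',g(y)).$$
By (3) and (4), $\tau(i,j)=\tau_0(f^i(x_0),g^j(y_0))$ is a tiling. It is clearly $|D|$-bounded.

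*A bounded tiling $\tau$ yields such relations.* Choose maps $i,j:D\to\mathbb N$ such that every column equals some column $i(x)$ and every row equals some row $j(y)$. Choose $f,g:D\to D$ such that column $i(f(x))$ equals column $i(x)+1$, and row $j(g(y))$ equals row $j(y)+1$. Let $F$ and $F'$ be the identity relation, and put
$$T_a=\{(x,y)\mid\tau(i(x),j(y))=a\},\quad G=\{(f(y),y)\mid y\in D\},\quad G'=\{(x,g(x))\mid x\in D\}.$$
These relations satisfy (1)–(4).

*The conditions are expressible by compatibility.* Give $\mathcal T(D)$ three registers $0,1,2$. Give $\mathcal S(D)$ a register for each relation name $X$ above and for each ordered pair $(X,Y)$ of names. A map $\mu$ as in Definition 3.3 then amounts to relations $r_0,r_1,r_2\subseteq D\times D$ for each register $r$ of $\mathcal S(D)$, recording where $\mu$ has value $+$. We write $H[\vec r]\otimes H'[\vec s]$ for a label that carries $H$ on $\vec r$ in $\mathcal S(D)$ and $H'$ on $\vec s$ in $\mathcal T(D)$.

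For all names $X,Y$, take with both signs the labels
$$\Delta_1[X]\otimes\Delta_2[0,1],\qquad\Delta_1[X]\otimes\Delta_2[0,2],$$
$$\Delta_2[X,(X,Y)]\otimes\Delta_1[1],\qquad\Delta_2[Y,(X,Y)]\otimes\Delta_1[2].$$
Together they say exactly that $X_1=X_2=\overline{X_0}$, that $(X,Y)_1=X_0$, and that $(X,Y)_2=Y_0$. We read $X_0$ as the relation named $X$.

Conditions (1) and (2) are now expressed by the positive labels
$$\Delta_{|\Sigma|}[(T_a)_{a\in\Sigma}]\otimes\Delta_1[0],\qquad E[T_o]\otimes E[0],$$
$$\Delta_1[F]\otimes E[0],\quad E[G]\otimes\Delta_1[0],\quad E[F']\otimes\Delta_1[0],\quad\Delta_1[G']\otimes E[0].$$
Conditions (3) and (4) are expressed by the negative labels
$$J[(T_a,F),(T_b,G)]\otimes J[1,2]\quad\text{for }(a,b)\notin\mathit{Hor},$$
$$J[(T_a,T_b),(F',G')]\otimes J[1,2]\quad\text{for }(a,b)\notin\mathit{Ver}.$$
Indeed, the product of edges $\{x\}+\{x'\}$ and $\{y\}+\{y'\}$ has four entries, which are the four conjuncts of the respective condition. ∎

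**Theorem 6.4 (Complexity).** *$KM$ is TOWER-complete. For each $k\ge1$, the set of its theorems of depth at most $18k+19$ is $k$-NEXPTIME-hard. Moreover, every logic between $KM$ and $KM4_2$ is TOWER-hard.*

*Proof.* The upper bound is Proposition 2.3.

For the lower bound, let a domino system be given, together with numbers $m\ge1$ and $n$ in unary. Let $D_0$ have $m$ elements, and put $D=\mathcal P^nD_0$, so that $|D|=\exp_n(m)$. Corollary 4.6, $n$ applications of Lemma 6.1, and Lemma 4.5 give programs $\pi$ and $\rho$ of length $9n+9$ with
$$\pi\mathbf 1\simeq\mathcal S(D),\qquad\rho\mathbf 1\simeq\mathcal T(D).$$
Each starts from a single label, say $s$ for $\pi$ and $t$ for $\rho$. By Lemmas 3.4 and 6.3 and Corollary 3.6, there is an $\exp_n(m)$-bounded tiling iff $\rho^\top\pi\mathbf 1$ has no $t$-clause.

Let $\iota$ be the layer on $\{s\}$ with $B(s)=\{s\}$, so that $\iota\mathbf 1\simeq\mathbf 1$. Let $\lambda$ be the lasso of $\rho^\top\pi$ and $\iota$, and put
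$$\phi=q_t\wedge\Box^{<18n+18}\theta_\lambda .$$
This formula is computable in polynomial time and has depth $18n+19$. If a bounded tiling exists, then $\neg\phi\in KM$ by Theorem 5.1(1). Otherwise $t$ survives, so $\phi$ is $KM$-consistent, and even $KM4_2$-consistent by Theorem 5.1(2).

It remains to note that the tiling problem is hard. Take a nondeterministic one-tape Turing machine all of whose runs halt. Let accepting configurations repeat forever, and let all other halting configurations have no successor. The usual encoding [Börger et al. 1997] computes from an input $x$, in polynomial time, a domino system whose tilings describe the infinite runs on $x$ row by row, with the origin tile enforcing the initial configuration.

If $x$ is rejected, there is no tiling. If $x$ is accepted within $T$ steps, then in the corresponding tiling all rows beyond $O(T)$ coincide, and so do all columns beyond $O(T+|x|)$. For a problem in TOWER, we may therefore take $m=1$ and $n$ elementary in $|x|$. For a problem in $k$-NEXPTIME, we take $n=k$ and $m$ polynomial in $|x|$. ∎

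The last part of the following corollary shows that the weak subformula property of rank-1 logics has no analogue for $KM$, even if all theorems of some fixed depth are admitted as axioms.

**Corollary 6.5.**

1. *The size of a smallest $KM$-frame satisfying a consistent formula has no elementary bound.*
2. *The size of a shortest Hilbert proof of a theorem of $KM$ has no elementary bound.*
3. *For every $r$, there is a theorem $\phi$ of $KM$ that cannot be derived by modus ponens and necessitation from $K$ and the formulas $\psi\sigma$, where $\psi\in KM$ has depth at most $r$ and $\sigma$ substitutes propositional combinations of subformulas of $\phi$.*

*Proof.* If (1) or (2) failed, exhaustive search would decide $KM$ in elementary time.

For (3), let $\phi$ have $m$ subformulas. Up to equivalence in $K$, there is a strongest theorem of $KM$ of depth at most $r$ in $m$ given variables. For fixed $r$, it is computable in elementary time, by enumerating normal forms and using Proposition 2.3. Let $\theta$ result from it by substituting the subformulas of $\phi$ for the variables. Then $\theta\in KM$, and $\theta$ implies each permitted formula $\psi\sigma$ in $K$. If (3) failed, we would thus have $\phi\in KM$ iff $\theta\vdash_K\phi$. Global consequence in $K$ is in EXPTIME, so $KM$ would again be elementary. ∎

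## 7. Undecidability and Incompleteness

Under a global assumption, a program can run forever. We use this first to simulate a cellular automaton. A set of Wang tiles is *NW-deterministic* if each tile is determined by the colours of its north and west sides. We rely on the following theorem of Kari [1992]: *it is undecidable whether a finite NW-deterministic set of Wang tiles admits a tiling of the plane.*

**Theorem 7.1 (Undecidability).** *Global consequence is undecidable in $KM$, and in every logic between $KM$ and $KM4_2$. The logic $KM4_2$ is itself undecidable.*

*Proof.* Let $\Sigma$ be an NW-deterministic tile set. Following Kari, let $f(a,b)$ be the tile that fits east of $a$ and south of $b$, if there is one. Extend $f$ to a partial map on words by
$$f(a_0\dots a_k)=f(a_0,a_1)\dots f(a_{k-1},a_k).$$
Let $V_n$ be the set of words $w$ of length $n+1$ for which the letter $\ell(w)=f^n(w)$ is defined. Such words are the diagonals of correctly tiled triangles. By compactness, $\Sigma$ tiles the plane iff all $V_n$ are nonempty.

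Say that $u,v\in V_n$ *overlap* if the last $n$ letters of $u$ are the first $n$ letters of $v$. We identify $V_{n+1}$ with the set of overlapping pairs $(u,v)$ for which $f(\ell(u),\ell(v))$ is defined. This letter is then $\ell(u,v)$, and two pairs $(u,v)$ and $(u',v')$ overlap iff $v=u'$.

Let $\mathcal G_n$ be the library with the sort $V_n$ and the templates
$$O=\{\{u\}+\{v\}\mid u,v\text{ overlap}\},\qquad L_a=\{\{u\}\mid\ell(u)=a\}\quad(a\in\Sigma).$$
The system $\langle\mathcal G_n\rangle$ has a clause iff $V_n\neq\emptyset$. We show that $\langle\mathcal G_n\rangle\leadsto_9\langle\mathcal G_{n+1}\rangle$ by a program $\rho$ that does not depend on $n$.

Let $\Lambda$ be the formula $\bigwedge_aL_a(\overline{W_a})$. It says that $W_a\supseteq\ell^{-1}(a)$ for all $a$. The template $H=\{\{u\}+\{v\}\mid(u,v)\in V_{n+1}\}$ is defined by
$$H(X,Y)\iff\exists(W_a)_{a\in\Sigma}.\ \Lambda\wedge\bigwedge_{f(a,b)\text{ defined}}O(X\cap W_a,\,Y\cap W_b).$$
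Add $H$ to the library and make it a sort, which we identify with $V_{n+1}$. The templates of $\mathcal G_{n+1}$ are then defined by
$$\begin{aligned}
L'_c(Z)&\iff\exists(W_a)_{a\in\Sigma}.\ \Lambda\wedge\bigwedge_{f(a,b)=c}H^\bullet(W_a,W_b,Z),\\
O'(Z,Z')&\iff\exists Y.\ H^\bullet(V_n,Y,Z)\wedge H^\bullet(\overline Y,V_n,Z').
\end{aligned}$$
The formulas for $H$ and $L'_c$ are correct because predicates of templates are closed under subsets, so that $W_a=\ell^{-1}(a)$ is the best choice. The formula for $O'$ says that some $Y$ contains all first components of pairs in $Z'$ and no second component of a pair in $Z$. This holds iff no pair in $Z$ overlaps a pair in $Z'$. Lemmas 4.3 and 4.5 now provide $\rho$.

By Corollary 4.6, take a program $\pi$ that starts from a single label $t$ and satisfies $\pi\mathbf 1\simeq\langle\mathcal G_0\rangle$. Then $V_n\ne\emptyset$ iff $\rho^n\pi\mathbf 1$ has a clause. By Corollary 3.6, this holds iff $\pi^\top(\rho^\top)^n\mathbf 1$ has a $t$-clause. So if $\lambda$ is the lasso of $\pi^\top$ and $\rho^\top$, then $t$ survives iff $\Sigma$ tiles the plane.

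Let $KM\subseteq L\subseteq KM4_2$. By Theorem 5.1(1) and (2), we have $\theta_\lambda\vdash_L\neg q_t$ iff $t$ does not survive. This proves the first claim. The second follows because in $KM4_2$, global consequence $\theta\vdash\phi$ is equivalent to provability of $\Box^{<3}\theta\to\phi$. ∎

For incompleteness, we let the exponentiation of Lemma 6.1 run forever. Each finite part of this process is consistent, but a frame for all of it would give a descending sequence of cardinals. The counting step is Bernstein's classical diagonal argument, a form of which Goldblatt [1991] uses to refute (M).

For any template $E$ of type $(D)$, let $[D,E]$ be the system with one register $D$, carrying $\Delta_1$ under labels $u^+,u^-$ and $E$ under labels $b^+,b^-$. The superscripts indicate the signs. If $E\ne\emptyset$, let $\|E\|$ be the least cardinality of an edge of $E$.

**Lemma 7.2.** *There is a program $\rho$ from the label set $\{u^\pm,b^\pm\}$ to itself with the following properties.*

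1. *For every system $\mathcal S$, there are $D,E$ such that $\rho\mathcal S\simeq[D,E]$.*
2. *If $E\ne\emptyset$, then $\rho[D,E]\simeq[D',E']$ with $E'\ne\emptyset$ and $\|E'\|>\|E\|$.*

*Proof.* Triple the register to obtain the standard system of the library with sort $D$ and template $E$. Add the template
$$H=\{G+(e\setminus G)\mid G\subseteq e\in E\},$$
which is defined by $E(X\cup Y)$, and make it a sort. Say that $X\subseteq D$ *matches* the edge $G+(e\setminus G)$ if $X\cap e=G$. Let $E'$ consist of those $Z\subseteq H$ such that every $X\subseteq D$ matches a member of $Z$. Then $E'$ is defined by $\exists X.\,H^\bullet(X,\overline X,Z)$, so Lemma 4.5 produces $[H,E']$.

We end the program with the layer given by
$$U(u^\pm)=\{u^+\},\qquad A(b^\pm)=\{u^+\},\qquad B(b^\pm)=\{b^-\}.$$
Up to $\simeq$, this layer reproduces every system of the form $[D,E]$, and it turns an arbitrary system into one of that form. This gives (1).

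For (2), note that $H\in E'$ if $E\ne\emptyset$. Now let $Z\subseteq H$ with $|Z|\le\|E\|$, and enumerate its members as $G_\xi+(e_\xi\setminus G_\xi)$ for $\xi<|Z|$. By recursion, choose distinct elements $x_\xi\in e_\xi$. This is possible because fewer than $\|E\|$ elements have been used at each stage. The set $X=\{x_\xi\mid x_\xi\notin G_\xi\}$ differs from $G_\xi$ at $x_\xi$ for every $\xi$, so it matches no member of $Z$. Hence $Z\notin E'$. ∎

**Theorem 7.3 (Incompleteness).**

1. *There are formulas $\theta,\phi$ such that $\theta\nvdash_{KM}\phi$, although $\phi$ holds everywhere in each model on a $KM$-frame in which $\theta$ holds everywhere.*
2. *The logic $KM4_2$ is Kripke incomplete.*

*Proof.* Let $\lambda$ be the lasso of the empty program and the program $\rho$ of Lemma 7.2. Put $t=b^-$ and $\theta=\theta_\lambda$.

Choose any $[D,E]$ with $E\ne\emptyset$. By Lemma 7.2(2), each system $\rho^n[D,E]$ has a $t$-clause, and by Lemma 3.4 it has a morphism to $\rho^n\mathbf 1$. So $t$ survives. By Theorem 5.1(2), it follows that $\theta\nvdash_{KM}\neg q_t$, and that $q_t\wedge\Box^{<3}\theta$ is $KM4_2$-consistent.

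Suppose that in some model on a $KM$-frame, $\theta$ holds everywhere and $q_t$ somewhere. Apply Theorem 5.1(3), iterate the morphism using Lemma 3.4, and restrict to the labels $u^\pm,b^\pm$. This gives a system $\mathcal W$ with a $t$-clause, and morphisms
$$\mathcal W\to\rho\mathcal W\to\rho\rho\mathcal W .$$
By Lemma 7.2, we have $\rho\mathcal W\simeq[D,E]$ with $E\ne\emptyset$, and $\rho\rho\mathcal W\simeq[D',E']$ with $\|E'\|>\|E\|$. But under a morphism $[D,E]\to[D',E']$, the image of a smallest edge of $E$ includes an edge of $E'$. Hence $\|E'\|\le\|E\|$, a contradiction. This proves (1), with $\phi=\neg q_t$.

If $q_t\wedge\Box^{<3}\theta$ held at a state of a model on a $KM4_2$-frame, then $\theta$ would hold throughout the submodel generated by that state. We have just excluded this. So this consistent formula is satisfiable in no $KM4_2$-frame, which proves (2). ∎

**Remark 7.4.** The set $\{q_t\}\cup\{\Box^n\theta\mid n\in\mathbb N\}$ is $KM$-consistent and is satisfiable in no $KM$-frame. Thus Theorem 7.3(1) strengthens the results that $KM$ is not compact [Wang 1992] and not canonical [Goldblatt 1991].

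## 8. Conclusion

We have shown that the McKinsey axiom can carry out arbitrary programs over clause systems. From this we have

- determined the complexity of $KM$, which is TOWER-complete;
- ruled out elementary bounds on its models and proofs, as well as a weak subformula property;
- proved that its global consequence relation is undecidable and Kripke incomplete;
- obtained a Kripke incomplete logic axiomatised by two modal reduction principles.

The logic $KD$ is among the simplest instances of the generic PSPACE algorithm for rank 1. One axiom of rank 2 takes it to the highest complexity that Fine's theorem allows for any finite rank, although the models stay shallow. A general PSPACE criterion beyond rank 1 must therefore exclude the McKinsey axiom, and finding such a criterion remains a natural goal.

We have also left open the complexity of $KM$ with a fixed number of variables, the complexity of global consequence over $KM$-frames, and whether a single reduction principle can axiomatise a Kripke incomplete logic.
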